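\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prob}{Problem}
\newtheorem{defi}{Definition}
\newtheorem{obs}{Observation}
\newtheorem{fact}{Fact}
\newtheorem{convention}{Convention}

\newcommand{\T}{\mathsf{T}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Ent}{\mathrm{Ent}}

\title{Two-Dimensional Pattern Matching\\ Has No Burrows-Wheeler Transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Burrows-Wheeler Transform (BWT) rearranges a text so that a pattern can be searched with a few rank queries per character. Analogous transforms are known for trees and for several generalized matching problems, such as parameterized matching. For two-dimensional (2D) texts, none has been found. We prove that none exists.

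Let $\T$ be a square matrix of $N$ characters from an alphabet of size $\sigma$. An index has \emph{redundancy} $r$ if it occupies $N\log\sigma+r$ bits. It may encode $\T$ in any way. We obtain the following unconditional bounds on the number $t$ of $\Theta(\log N)$-bit cells read by a query.
\begin{itemize}
\item For constant $\sigma$, deciding whether a square pattern occurs requires $(r+1)\,t=\Omega(N/\log^{3/2}N)$ whenever $t\le 2^{\sqrt{\log N}}$. Redundancy $N^{1-\delta}$ forces $t=N^{\Omega(\delta)}$. On a binary string, the BWT handles patterns of the same size with redundancy $\Ot(N^{3/4})$ and $t=O(\log^2N)$.
\item For all $\sigma,t\le N^{\gamma}$, where $\gamma>0$ is a constant, returning the square adjacent to an occurrence requires $(r+1)\,t=\Omega(N\log\sigma)$. For polynomial alphabets and $t\le\log N$, this is tight on the patterns used in the proof.
\end{itemize}
The technique also shows that the BWT does not extend to one-dimensional patterns containing a single run of wildcards.

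\medskip\noindent
{\bf Keywords:} Succinct data structures, Burrows-Wheeler Transform, 2D pattern matching, Cell-probe lower bounds
\end{abstract}

\section{Introduction}

A text index is a representation of a text that answers pattern queries without a scan. Suffix trees and suffix arrays need $\Theta(N\log N)$ bits for a text of $N$ characters. The compressed suffix array~\cite{GV05} and the FM-index~\cite{FM05} reduced this to a size proportional to the text. The FM-index does so by replacing the text with its Burrows-Wheeler Transform (BWT)~\cite{BW94}. Throughout, $\T$ is a text of $N$ characters from an alphabet $\Sigma$ of size $\sigma\ge2$, $P$ is a pattern of $|P|$ characters, logarithms are binary, and $\Ot(\cdot)$ hides factors polylogarithmic in $N$.

The BWT relies on the fact that two suffixes with the same first character keep their order when that character is removed. Ganguly, Shah, and Thankachan~\cite{GST16} pointed to two problems where this fails, parameterized matching and 2D matching, and designed a transform for the first. Transforms are also known for labeled trees~\cite{FLMM09}, structural matching~\cite{GST16}, and Cartesian tree matching~\cite{KC21}. The second problem has resisted all attempts. We study its simplest version.

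\begin{prob}\label{prob:2d}
Let $\T$ be an $n\times n$ matrix over $\Sigma$, and $N=n^2\ge4$. Represent $\T$ so that, given a square matrix $P$, we can decide whether $P$ occurs in $\T$ as a contiguous submatrix.
\end{prob}

For example, let $\T$ have the rows $011$, $101$, $110$. The pattern with rows $01$, $10$ occurs at $(1,1)$ and $(2,2)$. The pattern with rows $11$, $11$ does not occur.

\subsection{Motivation}

To ask whether a 2D transform exists, we need a criterion that does not presuppose how it works. We use \emph{redundancy}, the number of bits stored beyond $N\log\sigma$. The BWT adds only the position of the end marker, and the structure that answers rank queries on it can be made very small. Hence a binary string can be searched with $O(|P|\log N)$ probes and redundancy $\Ot(N^{3/4})$ (Section~\ref{sec:bwt}). The same holds for parameterized matching on binary strings, by trying each renaming of the pattern.

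Any transform of matrices that can be searched with rank and select queries would give a similar index for Problem~\ref{prob:2d}. We rule out every such index, whatever its encoding.

\subsection{Contribution}

We work in the cell-probe model. Our main theorem is stated in terms of the number $b$ of bits read by a query. For $t$ probes to cells of $w$ bits, take $b=tw$.

\begin{thm}\label{thm:main}
There is a constant $C$ such that every index for Problem~\ref{prob:2d} with redundancy $r$, which reads at most $b$ bits on patterns of at most $2\log_\sigma N$ characters, satisfies
\[
(r+1)\,b\ \ge\ \frac{N}{\sigma^{C}\cdot 2^{C(\log b)^2/\log N}\cdot\sqrt{\log N}}\,.
\]
\end{thm}

Let $\sigma$ be constant. If $\log b=O(\sqrt{\log N})$, the right side is $\Omega(N/\sqrt{\log N})$. If $b=N^{o(1)}$, then $r\ge N^{1-o(1)}$. If $r\le N^{1-\delta}$, then $b=N^{\Omega(\delta)}$. At redundancy $\Ot(N^{3/4})$, the gap between one and two dimensions is therefore exponential.

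\begin{cor}\label{cor:nobwt}
Fix $\delta>0$. There is no injective map from binary $n\times n$ matrices to bit strings of length $N+O(N^{1-\delta})$ under which Problem~\ref{prob:2d} can be solved with $|P|^{O(1)}N^{o(1)}$ rank, select, and access queries on the image.
\end{cor}

The factor $\sigma^C$ disappears if the index can move from a pattern to the adjacent text. A \emph{context query} is given a $k\times k$ pattern that occurs in $\T$. It returns the $k\times k$ square immediately to the right of some occurrence, with blanks for positions outside $\T$. Any index that can locate one occurrence and extract a square supports this query.

\begin{thm}\label{thm:context}
There is a constant $\gamma>0$ such that the following holds for $\sigma,t\le N^\gamma$. An index with redundancy $r$ that answers context queries for patterns of at most $2\log_\sigma N$ characters, using $t$ probes to cells of $\Theta(\log N)$ bits, satisfies $(r+1)\,t=\Omega(N\log\sigma)$.
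\end{thm}

For $\sigma=N^{\gamma}$ these patterns have constant size. Thus no 2D index of $(1+o(1))N\log\sigma$ bits answers context queries in $O(|P|)$ time. For strings, such an index exists~\cite{BN14}. So the two cases differ even in the leading term of the space.

Our method also shows that a small relaxation of one-dimensional search is as hard. A \emph{gapped pattern} consists of a string $U$, then $g\ge0$ wildcards, then a string $V$.

\begin{thm}\label{thm:gap}
Let $\sigma\le N^{1/8}$ and $b\le N^{1/160}$. Suppose an index with redundancy $r$ for strings of length $N$ decides, reading at most $b$ bits, whether a gapped pattern with $|U|=|V|=O(\log_\sigma N)$ and $g=O(\log^2N)$ occurs. Then $(r+1)\,b=\Omega(N\log\sigma/\log N)$.
\end{thm}

Finally, a polynomial tradeoff is the correct form for Problem~\ref{prob:2d}, and Theorem~\ref{thm:context} is tight for large alphabets. The following bounds use known tools, and we include them for comparison.

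\begin{thm}\label{thm:upper}
Let $\sigma\le N$ be a power of two, and let cells have $\Theta(\log N)$ bits.
\begin{enumerate}[label=\emph{(\alph*)}]
\item For every integer $\tau\in[1,N]$, Problem~\ref{prob:2d} can be solved with redundancy $\Ot(N/\tau)$ and $\Ot(|P|\,\tau^4)$ probes.
\item If $\sigma=N^{\Omega(1)}$ and $1\le\tau\le\log N$, context queries for patterns of at most $2\log_\sigma N$ characters can be answered with redundancy $O(N\log\sigma/\tau)$ and $O(\tau)$ probes.
\end{enumerate}
\end{thm}

\subsection{Previous and Related Work}

Giancarlo~\cite{Gia95} introduced 2D suffix trees, which take $O(N\log N)$ bits. Patel and Shah~\cite{PS21} supported inverse suffix array queries in near-compact space. Ganguly, Gibney, Shah, and Thankachan~\cite{GGST25} gave a compact structure for 2D longest common extensions, and described compact 2D indexing as a major open problem. De and Kempa~\cite{DK25} proved conditional lower bounds for grammar-compressed matrices.

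Demaine and L\'opez-Ortiz~\cite{DL03} and G\'al and Miltersen~\cite{GM07} proved lower bounds for substring search when the text is stored verbatim. Arguments of that kind cannot exclude a transform, because they apply to strings as well. For arbitrary encodings, G\'al and Miltersen obtained a tradeoff of the same form as ours for polynomial evaluation. Their proof needs any two inputs to disagree on many queries, whereas changing one character of $\T$ changes few of our answers. Other bounds for arbitrary encodings include those of Golynski~\cite{Gol09} for searching combined with access, of P\u{a}tra\c{s}cu and Viola~\cite{PV10} for rank, and of Kempa and Kociumaka~\cite{KK26} for suffix array access. These give query times that are at most logarithmic. We know of no earlier unconditional bound that separates succinct indexing in one and two dimensions.

Our proof borrows three ideas. Fixing frequently read cells is standard~\cite{Gol09,PV10}. The passage to a dense distribution in Lemma~\ref{lem:normal} is from~\cite{GLMWZ16,CDGS18}. Running a succinct structure on random memory underlies Viola's approach through sampling~\cite{Vio12}; see also~\cite{AGMRS25}. The new part is Lemma~\ref{lem:key}, together with the geometry to which it is applied. The use of function inversion in Theorem~\ref{thm:upper} follows~\cite{CK19,ACDI24}.

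\subsection{Map}

Section~\ref{sec:background} fixes the model and recalls known structures. Section~\ref{sec:frames} introduces frames, which are families of overlapping queries, and puts an arbitrary index in a normal form. Section~\ref{sec:key} proves the key lemma. Sections~\ref{sec:decision},~\ref{sec:context}, and~\ref{sec:gap} derive Theorems~\ref{thm:main},~\ref{thm:context}, and~\ref{thm:gap}. Section~\ref{sec:upper} proves Theorem~\ref{thm:upper}, and Section~\ref{sec:discussion} lists what remains open.

\section{Background}\label{sec:background}

\subsection{The Model}

An \emph{index} consists of an injective map $\T\mapsto\M(\T)\in\{0,1\}^S$ and a deterministic decision tree for each query. An internal node of a tree reads one bit of the memory $\M(\T)$, and a leaf holds an answer. Computation is free. The redundancy is $r=S-N\log\sigma\ge0$. For Problem~\ref{prob:2d} injectivity is automatic, since $\T$ itself is a valid pattern.

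\begin{convention}
We write $\ell=\log N$. The trees under consideration have depth at most $b$, where $b\ge1$, and no tree reads a bit twice on one path. We assume $S\le2N\log\sigma$, as otherwise all our lower bounds are immediate.
\end{convention}

\subsection{Burrows-Wheeler Transform and FM-Index}\label{sec:bwt}

The BWT of a string is a permutation of its characters and one end marker, from which the string can be recovered. Backward search counts the occurrences of $P$ with $O(|P|)$ rank queries on it~\cite{FM05}.

\begin{fact}[\cite{Pat08}]\label{fact:rank}
A bit string of length $u$ can be stored in $u+\Ot(u^{3/4})$ bits so that a rank query takes $O(\log u)$ probes to cells of $\Theta(\log u)$ bits.
\end{fact}

Access and select reduce to $O(\log u)$ rank queries. Applying Fact~\ref{fact:rank} to the BWT of a binary string, with the position of the end marker stored separately, gives redundancy $\Ot(N^{3/4})$ and $O(|P|\log N)$ probes. See~\cite{SW19} for a version in compressed space.

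\subsection{Function Inversion}

The next two facts are needed only in Section~\ref{sec:upper}.

\begin{fact}[\cite{FN99}; see~\cite{GGHPV20} for this form]\label{fact:fn}
For every $f:[D]\to[D]$ and $\tau\in[1,D]$, there is a structure of $\Ot(D/\tau)$ bits that finds a preimage of any given value, if one exists, with $\Ot(\tau^3)$ probes and evaluations of $f$.
\end{fact}

\begin{fact}[\cite{MRRR12}]\label{fact:perm}
For every permutation $f$ of $[D]$ and $\tau\ge1$, there is a structure of $O(D+(D\log D)/\tau)$ bits that evaluates $f^{-1}$ with $O(\tau)$ probes and evaluations of $f$.
\end{fact}

\section{Frames}\label{sec:frames}

We first give the intuition. Take a small region of the text and query $J$ overlapping windows of it. All $J$ queries succeed. An index with little redundancy looks nearly random to so few queries, so consider what they do on random memory. We will show that each query can succeed only by doing something improbable: it gives the expected answer by chance, or it runs into bits that belong to another query. The probabilities of these events multiply. If their product is much smaller than the reciprocal of the number of contents the region can have, we get a contradiction.

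We therefore need many windows that differ a lot from each other, inside a region of small area. This is where the second dimension helps. Shifting a $k\times k$ window by $s$ replaces $sk$ of its characters, yet a grid of such shifts uses only $s^2$ characters per window.

\begin{defi}
A \emph{$\lambda$-frame} consists of a set $R$ of positions, $Q\ge1$ pairwise disjoint translates of $R$ inside the text (the \emph{regions}), and subsets $F_1,\dots,F_J$ of $R$ (the \emph{windows}). The windows have a common size $m$ and satisfy
\begin{equation}\label{eq:frame}
\sigma^m\ge2^{\lambda}N,\qquad \sigma^{|F_i\cap F_j|}\le2^{-4\lambda}N\quad\text{for } i\ne j.
\end{equation}
The \emph{rate} of the frame is $\rho=|R|\log\sigma/J$. The frame is \emph{admissible} if
\begin{equation}\label{eq:adm}
\max\{256,\ J,\ b,\ N/Q,\ \log(4N\log\sigma+1)\}\le2^{\lambda/10}.
\end{equation}
\end{defi}

A \emph{content} is an element $z\in\Sigma^R$, and $z_j$ is its restriction to $F_j$. The \emph{density} of a set of contents is its size divided by $\sigma^{|R|}$. A pattern $y\in\Sigma^{F_j}$ \emph{occurs} in $\T$ if some translate of $F_j$ inside $\T$ carries $y$. There are at most $N$ such translates. Let $A_{j,y}$ be the decision tree of the index for this pattern. The \emph{$j$th query of a region} with content $z$ is $A_{j,z_j}$.

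\subsection{Rare Contents}

For a set $\G$ of texts, we repeatedly use the following experiment. Choose $\T$ uniformly from $\G$, choose one of the $Q$ regions uniformly, and let $Z$ be its content in $\T$.

\begin{lem}\label{lem:rare}
Suppose $\lambda\ge32$ and
\begin{equation}\label{eq:large}
\log|\G|\ \ge\ N\log\sigma-\lambda Q/32.
\end{equation}
Then $\Pr[Z\in B]\le1/8$ for every set $B$ of contents of density at most $2^{-\lambda/2}$.
\end{lem}

\begin{proof}
Let $Z^{(a)}$ be the content of region $a$, and $q_a=\Pr[Z^{(a)}\in B]$. Conditioning on whether $Z^{(a)}\in B$ bounds its Shannon entropy by $1+|R|\log\sigma-q_a\lambda/2$. The regions are disjoint, so subadditivity gives
\[
\log|\G|=\Ent(\T)\le N\log\sigma+Q-\frac{\lambda}{2}\sum_a q_a .
\]
By~\eqref{eq:large}, the average of the $q_a$ is at most $(1+\lambda/32)/(\lambda/2)\le1/8$.
\end{proof}

\subsection{A Normal Form for the Index}

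We now discard texts until the memory is nearly uniform and no bit is read by many regions. Put
\[
r_0=r+1+2^{-\lambda/2}\,Q/b .
\]

\begin{lem}\label{lem:normal}
Consider an admissible frame, a set $\G_0$ containing at least half of all texts, and $\eta\in(0,1]$. There are a set $\G\subseteq\G_0$ and a partition of the memory bits into \emph{fixed} and \emph{free} bits, such that each fixed bit has the same value for all $\T\in\G$ and the following hold.
\begin{enumerate}[label=\emph{(\alph*)}]
\item $\log|\G|\ge N\log\sigma-2r_0/\eta$.
\item For uniform $\T\in\G$, any $d$ free bits take any prescribed values with probability at most $2^{-(1-\eta)d}$.
\item For every $\T\in\G$, every $j$, and every free bit $c$, at most a fraction $2^\lambda/N$ of the regions have a $j$th query that reads $c$ on $\M(\T)$.
\end{enumerate}
\end{lem}

\begin{proof}
Call a bit \emph{hot} for $\T$ if more than $2^\lambda Q/N$ of the $JQ$ queries of the regions read it on $\M(\T)$. There are at most $x=JbN2^{-\lambda}$ hot bits. Hence the list of hot bits with their values has at most $(2S+1)^x$ possibilities. By~\eqref{eq:adm},
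\[
x\log(2S+1)=\frac Qb\cdot Jb^2\cdot\frac NQ\cdot\log(2S+1)\cdot2^{-\lambda}\le2^{-\lambda/2}\,\frac Qb .
\]
Let $\G_1$ consist of the texts in $\G_0$ with the most common list. Then $|\G_1|\ge2^{S-r_0}$.

For an assignment $\alpha$ of values to $|\alpha|$ memory bits, let $\G_\alpha$ be the set of texts in $\G_1$ whose memory agrees with $\alpha$. Choose $\alpha$ to maximize $|\G_\alpha|\,2^{(1-\eta)|\alpha|}$, and let $\G=\G_\alpha$. The fixed bits are the hot bits and the bits assigned by $\alpha$. This gives (c). Comparing $\alpha$ with its extensions gives (b). Comparing it with the empty assignment, and using injectivity, gives
\[
2^{S-r_0}\le|\G|\,2^{(1-\eta)|\alpha|}\le2^{S-\eta|\alpha|}.
\]
Thus $|\alpha|\le r_0/\eta$, and $\log|\G|\ge S-r_0-|\alpha|\ge N\log\sigma-2r_0/\eta$.
\end{proof}

From now on, the values of the fixed bits are substituted into all trees, so the trees read only free bits. \emph{Random memory} means that the free bits are independent and uniform. Summing (b) over leaves yields the following.

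\begin{obs}\label{obs:transfer}
Consider a decision tree of depth at most $d$ on the free bits, and any set of its leaves. The probability of reaching this set on $\M(\T)$, for uniform $\T\in\G$, is at most $2^{\eta d}$ times the probability of reaching it on random memory.
\end{obs}

\section{Separating the Queries of a Frame}\label{sec:key}

Fix an admissible frame and a set $\G$ given by Lemma~\ref{lem:normal}. Suppose that for each $j$ and each content $z$ we specify an \emph{expected answer} $a_j(z)$. Let $p_j(z)$ be the probability that $A_{j,z_j}$ returns $a_j(z)$ on random memory.

\begin{lem}\label{lem:key}
Assume~\eqref{eq:large}. Assume also that with probability at least $3/4$ over $\T\in\G$ and the region, the following holds for all $j$: the tree $A_{j,Z_j}$ returns $a_j(Z)$ on $\M(\T)$, and $p_j(Z)\le\varepsilon$. Then
\[
2^{\rho+\eta b}\,\bigl(\varepsilon+2Jb\,2^{-\lambda}\bigr)\ \ge\ \frac12 .
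\]
\end{lem}

The rest of this section proves the lemma. We first prune the trees so that they spread their reads on random memory too. We then give each query a territory, and show that queries rarely enter foreign territories. Finally we build a test that real memory often passes and random memory almost never does.

\subsection{Pruning}

Let $u$ be a node of $A_{j,y}$ at depth $d$. Define
\[
\nu(u)=\Pr[\,Z_j=y\text{ and }A_{j,y}\text{ visits }u\text{ on }\M(\T)\,],\qquad \mu(u)=\sigma^{-m}2^{-d}.
\]
Call $u$ \emph{light} if $\nu(u)<\mu(u)/(8J)$. The \emph{pruned tree} $A'_{j,y}$ is obtained by turning every topmost light node into a leaf that gives no answer.

For a fixed $j$, the values $\mu(u)$ of the topmost light nodes, taken over all $y$, sum to at most $1$. So their values $\nu(u)$ sum to at most $1/(8J)$. Therefore
\begin{equation}\label{eq:light}
\Pr[\text{some query of the chosen region visits a light node on }\M(\T)]\le1/8 .
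\end{equation}

Let $\pi_j(y,c)$ be the probability that $A'_{j,y}$ reads the bit $c$ on random memory. Note that $\sum_c\pi_j(y,c)\le b$. Internal nodes of pruned trees are not light. Summing over the internal nodes $u$ that read $c$, in the trees $A'_{j,y}$ for all $y$, we get
\begin{equation}\label{eq:load}
\sigma^{-m}\sum_y\pi_j(y,c)=\sum_u\mu(u)\le8J\sum_u\nu(u)\le\frac{8J\,2^\lambda}{N}.
\end{equation}
The last step uses Lemma~\ref{lem:normal}(c) and the fact that a run visits at most one such node.

\subsection{Territories}

The \emph{territory} of the query $(j,y)$ is
\[
K_j(y)=\{\,c\mid\pi_j(y,c)\ge2^{-\lambda}\,\}.
\]
It depends on the query but not on the free bits. Call a content $z$ \emph{crowded} if, for some $i\ne j$,
\begin{equation}\label{eq:crowded}
\sum_{c\in K_i(z_i)}\pi_j(z_j,c)>2^{-\lambda}.
\end{equation}

We claim that the crowded contents have density at most $2^{-\lambda/2}$. By~\eqref{eq:load} and Markov's inequality, a given bit $c$ lies in $K_i(y)$ for at most a fraction $8J2^{2\lambda}/N$ of all $y$. Let $z$ be uniform in $\Sigma^R$. Given $z_j$, the pattern $z_i$ is uniform over a fraction $\sigma^{-|F_i\cap F_j|}$ of all patterns. So by~\eqref{eq:frame},
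\[
\Pr[\,c\in K_i(z_i)\mid z_j\,]\le2^{-4\lambda}N\cdot\frac{8J2^{2\lambda}}{N}=8J\,2^{-2\lambda}.
\]
The left side of~\eqref{eq:crowded} thus has expectation at most $8Jb\,2^{-2\lambda}$. Markov's inequality and a union bound over $(i,j)$ bound the density by $8J^3b\,2^{-\lambda}$, which is at most $2^{-\lambda/2}$ by~\eqref{eq:adm}. Lemma~\ref{lem:rare} now gives
\begin{equation}\label{eq:notcrowded}
\Pr[Z\text{ is crowded}]\le1/8 .
\end{equation}

\subsection{The Test of a Content}

The \emph{test of $z$} has $J$ rounds. Round $j$ runs $A'_{j,z_j}$ and ends in one of three ways.
\begin{enumerate}
\item The tree is about to read a bit of $K_i(z_i)$ for some $i\ne j$. The round stops without reading it, and passes.
\item The tree is about to read a bit that an earlier round has read. The round stops without reading it, and passes.
\item The tree reaches a leaf. The round passes iff the leaf holds $a_j(z)$.
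\end{enumerate}
The test passes iff all rounds pass. It is a decision tree of depth at most $Jb$ that never reads a bit twice.

Call $z$ \emph{ordinary} if it is not crowded and $p_j(z)\le\varepsilon$ for all $j$. We claim that for ordinary $z$,
\begin{equation}\label{eq:test}
\Pr[\text{random memory passes the test of }z]\le\bigl(\varepsilon+2Jb\,2^{-\lambda}\bigr)^J .
\end{equation}

Condition on the first $j-1$ rounds, and let $U$ be the set of bits they read. Then $|U|\le Jb$. Because of the first stopping rule, $U$ is disjoint from $K_j(z_j)$. Round $j$ reads only bits outside $U$, and these are still uniform. So the round is distributed as an initial part of a run of $A'_{j,z_j}$ on fresh random memory. It can pass only if that run does one of the following.
\begin{itemize}
\item It reads a bit of $K_i(z_i)$ for some $i\ne j$. As $z$ is not crowded, this has probability at most $J2^{-\lambda}$.
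\item It reads a bit of $U$. Each such bit is outside $K_j(z_j)$, so this has probability at most $Jb\,2^{-\lambda}$.
\item It returns $a_j(z)$. This has probability at most $p_j(z)\le\varepsilon$.
\end{itemize}
Multiplying over the rounds proves~\eqref{eq:test}.

\subsection{Proof of Lemma~\ref{lem:key}}

By the hypothesis,~\eqref{eq:light}, and~\eqref{eq:notcrowded}, the following hold together with probability at least $3/4-1/8-1/8=1/2$: the content $Z$ is ordinary, no query of the region visits a light node, and every query returns its expected answer. In this event $\M(\T)$ passes the test of $Z$, since each round either stops early or reaches the expected answer.

So with probability at least $1/2$, the memory $\M(\T)$ passes the test of some ordinary content. There are at most $\sigma^{|R|}=2^{\rho J}$ contents. By Observation~\ref{obs:transfer} and~\eqref{eq:test},
\[
\frac12\ \le\ 2^{\rho J}\cdot2^{\eta Jb}\cdot\bigl(\varepsilon+2Jb\,2^{-\lambda}\bigr)^J .
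\]
Taking $J$th roots completes the proof. \qed

\section{Deciding Whether a Pattern Occurs}\label{sec:decision}

\subsection{Frames of Small Rate}

Here every leaf says yes or no, and the expected answer is always yes. To use Lemma~\ref{lem:key}, we show that a pattern which rarely occurs is also rarely accepted on random memory.

\begin{lem}\label{lem:decision}
Consider an admissible frame with $\rho\le\lambda/10-4$. If each $A_{j,y}$ decides whether $y$ occurs, then
\[
(r+1)\,b\ \ge\ 2^{-\rho-11}\lambda Q .
\]
\end{lem}

\begin{proof}
Let $\theta=2^{-\rho-4}$, so that $\theta\ge2^{-\lambda/10}$. Suppose that $(r+1)b<\theta\lambda Q/128$. Since also $2^{-\lambda/2}Q\le\theta\lambda Q/128$, we have $r_0b\le\theta\lambda Q/64$. Apply Lemma~\ref{lem:normal} to the set of all texts with $\eta=\theta/b$. Then $2r_0/\eta\le\lambda Q/32$, so~\eqref{eq:large} holds.

Let $q_j(y)$ be the probability that $y\in\Sigma^{F_j}$ occurs in a uniform $\T\in\G$. Observation~\ref{obs:transfer}, applied to the leaves of $A_{j,z_j}$ that say no, gives $1-q_j(z_j)\le2^{\theta}(1-p_j(z))$. As $2^{-\theta}\ge1-\theta$, it follows that
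\[
p_j(z)\le q_j(z_j)+\theta .
\]
At most $N$ patterns on $F_j$ occur in any one text, so $\sum_yq_j(y)\le N$. The contents with $q_j(z_j)>\theta$ for some $j$ therefore have density at most
\[
\frac{JN}{\theta\sigma^m}\le\frac{J2^{-\lambda}}{\theta}\le2^{-\lambda/2}.
\]
By Lemma~\ref{lem:rare}, with probability at least $7/8$ we have $p_j(Z)\le2\theta$ for all $j$. Every query of a region says yes on $\M(\T)$. Thus Lemma~\ref{lem:key} applies with $\varepsilon=2\theta$. Since $2Jb\,2^{-\lambda}\le\theta$ by~\eqref{eq:adm}, it gives
\[
\frac12\le2^{\rho+\theta}\cdot3\theta\le\frac38,
\]
a contradiction.
\end{proof}

Lemma~\ref{lem:decision} does not apply to ordinary substring search, as one would expect from Section~\ref{sec:bwt}. If the windows are intervals of a string, then~\eqref{eq:frame} forces their starting points to be at least $5\lambda/\log\sigma$ apart, and so $\rho\ge5\lambda$.

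\subsection{A Frame of Squares}

\begin{lem}\label{lem:squares}
Let $\max\{10^4\log\sigma,\sqrt\ell\}\le\lambda\le\ell/10^4$ and $b\le2^{\lambda/10}$. An $n\times n$ text has an admissible $\lambda$-frame whose windows are squares of at most $2\log_\sigma N$ characters, with
\[
Q\ge\frac{N\log\sigma}{72\,\ell}\qquad\text{and}\qquad
\rho\le162\log\sigma+\frac{450\lambda^2}{\ell}\le\frac{\lambda}{16}.
\]
Moreover, the square immediately to the right of each window lies in $R$.
\end{lem}

\begin{proof}
The hypothesis implies $\ell\ge10^8\log\sigma$. Put
\[
k=\Bigl\lceil\sqrt{(\ell+\lambda)/\log\sigma}\,\Bigr\rceil,\qquad
s=2+\Bigl\lceil\frac{5\lambda}{k\log\sigma}\Bigr\rceil .
\]
Then $\ell+\lambda\le k^2\log\sigma\le2\ell$ and $s<k$. Let $R$ be a $3k\times3k$ square. The windows are the $k\times k$ squares at offsets $(is,js)$ from its top left corner, for $0\le i,j<\lceil k/s\rceil$. All offsets are smaller than $k$, so each window and its right neighbor lie in $R$.

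The first condition in~\eqref{eq:frame} holds by the choice of $k$. Two distinct windows share at most $k(k-s)$ positions, and
\[
k(k-s)\log\sigma\le(k^2-2k)\log\sigma-5\lambda<(k-1)^2\log\sigma-5\lambda<\ell-4\lambda .
\]
This is the second condition.

Since $J\ge(k/s)^2$, we have $\rho\le9s^2\log\sigma$. From $s\le3+5\lambda/(k\log\sigma)$ and $k^2\log\sigma\ge\ell$, we get $s^2\log\sigma\le18\log\sigma+50\lambda^2/\ell$. Hence
\[
\rho\le162\log\sigma+450\lambda^2/\ell\le(0.0162+0.045)\lambda\le\lambda/16 .
\]
Tiling the text gives $Q=\lfloor n/3k\rfloor^2\ge N/(36k^2)\ge N\log\sigma/(72\ell)$ regions. Finally, every quantity in~\eqref{eq:adm} other than $b$ is at most $72\ell$, and $72\ell\le2^{\sqrt\ell/10}$ because $\ell\ge10^8$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:nobwt}}

Let $\lambda=10^4\log\sigma+10\log b+\sqrt\ell$.

If $\lambda>\ell/10^4$, then $\log\sigma=\Omega(\ell)$, or $\log b=\Omega(\ell)$, or $\ell=O(1)$. In each case the right side of Theorem~\ref{thm:main} is at most $1$ for a large enough $C$, and there is nothing to prove.

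Otherwise Lemma~\ref{lem:squares} applies, and $\rho\le\lambda/16\le\lambda/10-4$. We have $\lambda^2\le3(10^8\log^2\sigma+100\log^2b+\ell)$ and $10^8\log\sigma\le\ell$. So $\rho=O(\log\sigma+(\log b)^2/\ell)$. Lemma~\ref{lem:decision} gives
\[
(r+1)\,b\ \ge\ 2^{-\rho-11}\cdot\sqrt\ell\cdot\frac{N}{72\,\ell}.
\]
As $\sigma\ge2$, the constant factors can be absorbed into $\sigma^C$. This proves Theorem~\ref{thm:main}.

For Corollary~\ref{cor:nobwt}, store the image of the map using Fact~\ref{fact:rank}. The resulting index has $r=O(N^{1-\delta})+\Ot(N^{3/4})$, and reads $N^{o(1)}$ bits on patterns of at most $2\log N$ characters. This contradicts Theorem~\ref{thm:main}. \qed

\section{Reporting Contexts}\label{sec:context}

We prove Theorem~\ref{thm:context} with $\gamma=10^{-8}$, for sufficiently large $N$. A context query has many possible answers, and few of them can be likely on random memory. This lets us use much smaller $\varepsilon$ and larger $\eta$ than in Section~\ref{sec:decision}.

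Let $w=\Theta(\ell)$ be the cell size. Take $b=\max\{tw,\ell\}$ and $\lambda=\ell/10^4$, and use the frame of Lemma~\ref{lem:squares}. The expected answer $a_j(z)$ is the part of $z$ on the square to the right of $F_j$.

\subsection{Making the Answer Unique}

In a uniformly random text, two distinct translates of a window carry the same pattern with probability $\sigma^{-m}$. This holds even if they overlap, because the $m$ required equalities between positions form disjoint paths.

Call a region \emph{ambiguous} if the pattern in one of its windows has a second occurrence. The expected fraction of ambiguous regions is at most $JN\sigma^{-m}\le J2^{-\lambda}\le1/16$. Let $\G_0$ be the set of texts in which this fraction is at most $1/8$. By Markov's inequality, $\G_0$ contains at least half of all texts. In a region that is not ambiguous, every query must return its expected answer.

\subsection{Applying the Key Lemma}

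Suppose that $(r+1)b<\lambda^2Q/1024$. Then $r_0b\le\lambda^2Q/512$. Apply Lemma~\ref{lem:normal} to $\G_0$ with $\eta=\lambda/(8b)\le1$. We get $2r_0/\eta\le\lambda Q/32$, so~\eqref{eq:large} holds.

A tree $A_{j,y}$ returns at most $2^{\lambda/2}$ answers with probability greater than $2^{-\lambda/2}$ on random memory. For uniform $z$, the answer $a_j(z)$ is independent of $z_j$ and uniform over $\sigma^m$ values. So the contents with $p_j(z)>2^{-\lambda/2}$ for some $j$ have density at most $J2^{\lambda/2}\sigma^{-m}\le2^{-\lambda/2}$. By Lemma~\ref{lem:rare}, $Z$ is such a content with probability at most $1/8$. The chosen region is ambiguous with probability at most $1/8$.

Thus Lemma~\ref{lem:key} applies with $\varepsilon=2^{-\lambda/2}$. By~\eqref{eq:adm}, $2Jb\,2^{-\lambda}\le\varepsilon$, so it gives
\[
\frac12\le2^{\lambda/16+\lambda/8}\cdot2\cdot2^{-\lambda/2},
\]
which is false. Therefore $(r+1)b\ge\lambda^2Q/1024=\Omega(\ell\cdot N\log\sigma)$. Since $b=O(t\ell)$, Theorem~\ref{thm:context} follows. \qed

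\section{Patterns with a Gap}\label{sec:gap}

We prove Theorem~\ref{thm:gap} by constructing a frame of constant rate in a string. Let $N$ be sufficiently large, and put
\[
\lambda=\ell/16,\qquad d=\Bigl\lceil\frac{5\ell}{8\log\sigma}\Bigr\rceil,\qquad u=2\lceil\ell\rceil .
\]
As $\log\sigma\le\ell/8$, we have $5\ell/8\le d\log\sigma\le3\ell/4$.

Let $R$ be an interval of $u$ blocks, each of length $d$. The windows are the $J=u(u-1)/2$ unions of two distinct blocks. A pattern on a window is a gapped pattern with $|U|=|V|=d$ and $g\le ud=O(\log^2N)$.

A window has $m=2d$ positions, so $\sigma^m\ge2^{5\ell/4}\ge2^\lambda N$. Two windows share at most one block, and $\sigma^d\le2^{3\ell/4}=2^{-4\lambda}N$. Hence~\eqref{eq:frame} holds. The rate is
\[
\rho=\frac{2d\log\sigma}{u-1}\le1,
\]
and there are $Q=\lfloor N/(ud)\rfloor=\Omega(N\log\sigma/\ell^2)$ disjoint regions. The frame is admissible, because $b\le N^{1/160}=2^{\lambda/10}$ and the other quantities in~\eqref{eq:adm} are $O(\ell^2)$. Lemma~\ref{lem:decision} gives $(r+1)b\ge2^{-12}\lambda Q=\Omega(N\log\sigma/\ell)$. \qed

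\section{Upper Bounds}\label{sec:upper}

We prove Theorem~\ref{thm:upper}. Both indexes store $\T$ verbatim.

\subsection{Patterns of Every Size}

Following Giancarlo~\cite{Gia95}, we write a square as a string by listing its top left character and then its successive L-shaped layers. The string of a top left subsquare is then a prefix of the string of the square.

For each power of two $k<2n$, we do the following. Sort all positions by the string of the $k\times k$ square that starts there, using a special character outside $\T$ and breaking ties by position. Cut the sorted list into buckets of $\tau$ positions, and store the first position of each bucket. The bucket $\beta(p)$ of a position $p$ can be found by binary search with $\Ot(k^2)$ probes.

Next we make it possible to list a bucket. A random pairwise independent hash function $h$ into $[2\tau]$ gives $p$ a value that is unique within its bucket with probability at least $1/2$. So there are $O(\log N)$ such functions, at least one of which does this for each $p$. We store them. For each $h$, we also store the structure of Fact~\ref{fact:fn} for the map $p\mapsto(\beta(p),h(p))$, whose range has size at most $4N$. Inverting these maps at all $2\tau$ hash values lists a given bucket with $\Ot(k^2\tau^4)$ probes. The total extra space, over all $k$, is $\Ot(N/\tau)$ bits.

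Given $P$, take the least $k$ that is at least its side length, so that $k^2\le4|P|$. The occurrences of $P$ form an interval of the sorted list. A binary search among the stored positions either finds an occurrence, or finds one bucket that contains all occurrences. In the latter case we list the bucket and check each position. This proves part (a).

\subsection{Large Alphabets}

If $\sigma=N^{\Omega(1)}$, there are $O(1)$ pattern sizes to handle, and a square of any of these sizes can be read with $O(1)$ probes. Fix one size, and let $D$ be the number of distinct squares of that size in $\T$.

Mark one occurrence of each square in an $O(N)$-bit vector with constant-time select. Store a minimal perfect hash function $h$ from these squares to $[D]$, which takes $O(N)$ bits and constant time~\cite{HT01}. Let $f(i)$ be the hash value of the square at the $i$th marked position. Then $f$ is a permutation that can be evaluated with $O(1)$ probes, and we store the structure of Fact~\ref{fact:perm} for it.

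An occurring pattern $P$ lies at the marked position numbered $f^{-1}(h(P))$, and its context is read from $\T$. This takes $O(\tau)$ probes. The redundancy is $O(N+(N\log N)/\tau)=O(N\log\sigma/\tau)$, which proves part (b). \qed

\section{Discussion}\label{sec:discussion}

Our bounds do not forbid succinct 2D indexes. Theorem~\ref{thm:upper}(a) gives redundancy $o(N)$ with $\Ot(|P|)$ probes. They show that in two dimensions each reduction in redundancy costs a nearly proportional increase in query time, up to polynomial time, which the BWT avoids in one dimension.

Three questions remain. First, the exponent of the tradeoff for Problem~\ref{prob:2d} is not determined. On the small patterns of Theorem~\ref{thm:main}, the problem is an instance of function inversion, so a polynomially stronger lower bound would also improve Yao's bound for that problem~\cite{Yao90,CK19}. Second, we do not know whether the factor $\sigma^C$ can be removed for decision queries, as it was for context queries. Third, our argument does not cover order-preserving matching~\cite{GPST21}, where the windows are intervals. It would be interesting to know whether that problem has a transform.

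\begin{thebibliography}{99}

\bibitem{AGMRS25} Y.~Alekseev, M.~G\"o\"os, K.~Myasnikov, A.~Riazanov, and D.~Sokolov. Sampling permutations with cell probes is hard. arXiv:2512.02724, 2025.

\bibitem{ACDI24} B.~Aronov, J.~Cardinal, J.~Dallant, and J.~Iacono. A general technique for searching in implicit sets via function inversion. In \emph{SOSA}, 2024.

\bibitem{BN14} D.~Belazzougui and G.~Navarro. Alphabet-independent compressed text indexing. \emph{ACM Trans. Algorithms}, 10(4), 2014.

\bibitem{BW94} M.~Burrows and D.~J. Wheeler. A block-sorting lossless data compression algorithm. Technical Report 124, Digital Equipment Corporation, 1994.

\bibitem{CDGS18} S.~Coretti, Y.~Dodis, S.~Guo, and J.~Steinberger. Random oracles and non-uniformity. In \emph{EUROCRYPT}, 2018.

\bibitem{CK19} H.~Corrigan-Gibbs and D.~Kogan. The function-inversion problem: Barriers and opportunities. In \emph{TCC}, 2019.

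\bibitem{DK25} R.~De and D.~Kempa. Optimal random access and conditional lower bounds for 2D compressed strings. arXiv:2510.19750, 2025.

\bibitem{DL03} E.~D. Demaine and A.~L\'opez-Ortiz. A linear lower bound on index size for text retrieval. \emph{J. Algorithms}, 48(1), 2003.

\bibitem{FLMM09} P.~Ferragina, F.~Luccio, G.~Manzini, and S.~Muthukrishnan. Compressing and indexing labeled trees, with applications. \emph{J. ACM}, 57(1), 2009.

\bibitem{FM05} P.~Ferragina and G.~Manzini. Indexing compressed text. \emph{J. ACM}, 52(4), 2005.

\bibitem{FN99} A.~Fiat and M.~Naor. Rigorous time/space trade-offs for inverting functions. \emph{SIAM J. Comput.}, 29(3), 1999.

\bibitem{GM07} A.~G\'al and P.~B. Miltersen. The cell probe complexity of succinct data structures. \emph{Theor. Comput. Sci.}, 379(3), 2007.

\bibitem{GGST25} A.~Ganguly, D.~Gibney, R.~Shah, and S.~V. Thankachan. Two-dimensional longest common extension queries in compact space. In \emph{STACS}, 2025.

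\bibitem{GPST21} A.~Ganguly, D.~Patel, R.~Shah, and S.~V. Thankachan. LF successor: Compact space indexing for order-isomorphic pattern matching. In \emph{ICALP}, 2021.

\bibitem{GST16} A.~Ganguly, R.~Shah, and S.~V. Thankachan. Parameterized pattern matching -- succinctly. arXiv:1603.07457, 2016.

\bibitem{Gia95} R.~Giancarlo. A generalization of the suffix tree to square matrices, with applications. \emph{SIAM J. Comput.}, 24(3), 1995.

\bibitem{GGHPV20} A.~Golovnev, S.~Guo, T.~Horel, S.~Park, and V.~Vaikuntanathan. Data structures meet cryptography: 3SUM with preprocessing. In \emph{STOC}, 2020.

\bibitem{Gol09} A.~Golynski. Cell probe lower bounds for succinct data structures. In \emph{SODA}, 2009.

\bibitem{GLMWZ16} M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson, and D.~Zuckerman. Rectangles are nonnegative juntas. \emph{SIAM J. Comput.}, 45(5), 2016.

\bibitem{GV05} R.~Grossi and J.~S. Vitter. Compressed suffix arrays and suffix trees with applications to text indexing and string matching. \emph{SIAM J. Comput.}, 35(2), 2005.

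\bibitem{HT01} T.~Hagerup and T.~Tholey. Efficient minimal perfect hashing in nearly minimal space. In \emph{STACS}, 2001.

\bibitem{KK26} D.~Kempa and T.~Kociumaka. Cell-probe lower bounds and complexity-preserving reductions for suffix array queries. arXiv:2608.19172, 2026.

\bibitem{KC21} S.-H. Kim and H.-G. Cho. A compact index for Cartesian tree matching. In \emph{CPM}, 2021.

\bibitem{MRRR12} J.~I. Munro, R.~Raman, V.~Raman, and S.~S. Rao. Succinct representations of permutations and functions. \emph{Theor. Comput. Sci.}, 438, 2012.

\bibitem{PS21} D.~Patel and R.~Shah. Inverse suffix array queries for 2-dimensional pattern matching in near-compact space. In \emph{ISAAC}, 2021.

\bibitem{Pat08} M.~P\u{a}tra\c{s}cu. Succincter. In \emph{FOCS}, 2008.

\bibitem{PV10} M.~P\u{a}tra\c{s}cu and E.~Viola. Cell-probe lower bounds for succinct partial sums. In \emph{SODA}, 2010.

\bibitem{SW19} S.~Sinha and O.~Weinstein. Local decodability of the Burrows-Wheeler transform. In \emph{STOC}, 2019.

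\bibitem{Vio12} E.~Viola. The complexity of distributions. \emph{SIAM J. Comput.}, 41(1), 2012.

\bibitem{Yao90} A.~C.-C. Yao. Coherent functions and program checkers. In \emph{STOC}, 1990.

\end{thebibliography}

\end{document}
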